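# Likelihood inference with crossed random effects for arbitrary two-way designs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop the first-order theory of exact maximum likelihood in the logistic mixed model with crossed random effects, without conditions on balance, sparsity, cell sizes or relative growth rates. For any number of factors, we determine the optimal rate for every linear function of the parameters and show that the global maximum likelihood estimator (MLE) attains it. For two factors, we prove local asymptotic mixed normality, normality of the studentized MLE, Wilks' theorem and the Bernstein–von Mises theorem. For three or more factors, these conclusions hold in bounded-degree designs and in dense designs, but the underlying quadratic expansion can fail in general.

## 1. Introduction and results

There are $K\ge2$ factors. Factor $k$ has $m_k$ levels, and $q=\sum_k m_k$. Observation $e\in\{1,\dots,N\}$ has covariates $x_e\in\mathbb R^p$ and one level of each factor, recorded by $z_e\in\{0,1\}^q$. The random effects $u_i$ are independent, and are $N(0,v_k)$ on factor $k$. Given $u$, the binary responses are independent with
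$$P(y_e=1\mid u)=\mu(\eta_e),\qquad \eta=X\beta+Zu,\qquad \mu=b',\quad b(x)=\log(1+e^x).$$
The parameter is $\theta=(\beta,v)\in\mathbb R^d$, where $d=p+K$. The likelihood $P_\theta(y)=e^{\ell(\theta)}$ is a $q$-dimensional integral that in general does not factorize. The case $K=2$ is Example 1 of Jiang (2013), with any set of observed cells and any numbers of replicates.

### Previous results

Jiang (2013) proved consistency of the MLE by his subset argument, which Ekvall and Jones (2020) developed further. Jiang (2025) obtained the first asymptotic normality theorem for the MLE in generalized linear mixed models with crossed effects. His proof uses a second-order Laplace approximation, a tool for the dense regime in which each random effect is determined by many observations. For sparse and unbalanced data, Bellio, Ghosh, Owen and Varin (2025) call even the rate of convergence "one of the main open questions".

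More is known in neighbouring settings:

- linear mixed models (Miller 1977; Lyu, Sisson and Welsh 2024; Jiang, Wand and Ghosh 2024; Ekvall and Bottai 2025);
- independent clusters (Jiang, Wand and Bhaskaran 2022; Gao, Mo and Lyu 2026);
- composite-likelihood estimators (Bellio et al. 2025; Xu, Reid and Kong).

I know of no previous sharp rate or limit theorem for the MLE on general crossed designs.

### New results

Define the design matrix
$$\Gamma=\operatorname{diag}\big(X^\top(I+ZZ^\top)^{-1}X,\ m_1,\dots,m_K\big),$$
and put $\|h\|^2=h^\top\Gamma h$ and $\lambda=\lambda_{\min}(\Gamma)$. We consider any sequence of designs satisfying the following.

- **(A1)** $p$ and $K$ are fixed and the covariates are uniformly bounded. The true value $\theta_0$ is interior to a fixed compact set $\Theta\subset\mathbb R^p\times(0,\infty)^K$.
- **(A2)** $\lambda\to\infty$.
- **(A3)** For some $c_0>0$ and every $k$, at least $c_0m_k$ levels of factor $k$ occur in two observations that share no other level.

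Condition (A2) is necessary for uniformly consistent estimation, by Lemma 1(a). For $K=2$, (A3) says that a positive fraction of the rows meet at least two columns, and vice versa.

Let $\hat\theta$ be any global maximizer of $\ell$ on $\Theta$, and let $\hat I=-\nabla^2\ell(\hat\theta)$. Put
$$\theta_t=\theta_0+\Gamma^{-1/2}t,\quad \Lambda(t)=\ell(\theta_t)-\ell(\theta_0),\quad S=\nabla\Lambda(0),\quad J=-\nabla^2\Lambda(0).$$

**Theorem 1 (optimal rates, any $K$).** Under (A1)–(A3), $\|\hat\theta-\theta_0\|=O_P(1)$. Hence, for any nonzero vectors $l=l_N$,
$$l^\top(\hat\theta-\theta_0)=O_P\big((l^\top\Gamma^{-1}l)^{1/2}\big).$$
No estimator of $l^\top\theta$ has error of smaller order uniformly over $\|\theta-\theta_0\|\le1$.

Thus $v_k$ is estimated at rate $m_k^{-1/2}$, however few levels the other factors have. Each regression coefficient has the rate of generalized least squares in the linear mixed model with the same design.

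**Theorem 2 (arbitrary two-way designs).** Let $K=2$ and assume (A1)–(A3).

**(a)** For every $R$,
$$\sup_{|t|\le R}\big|\Lambda(t)-t^\top S+\tfrac12t^\top Jt\big|\to_P0 .$$
The sequence $(S,J)$ is tight. In each of its limit laws, $J$ is almost surely positive definite and $S\mid J\sim N(0,J)$. Moreover $\Gamma^{1/2}(\hat\theta-\theta_0)=J^{-1}S+o_P(1)$, and
$$J^{1/2}\Gamma^{1/2}(\hat\theta-\theta_0)\Rightarrow N(0,I_d).$$

**(b)** For any nonzero vectors $l=l_N$, $\ l^\top(\hat\theta-\theta_0)/(l^\top\hat I^{-1}l)^{1/2}\Rightarrow N(0,1)$.

**(c)** If $\mathcal A$ is an affine subspace of codimension $j$ containing $\theta_0$, then $2(\max_\Theta\ell-\max_{\Theta\cap\mathcal A}\ell)\Rightarrow\chi^2_j$.

**(d)** For a prior with continuous positive density on $\Theta$, the total variation distance between the posterior and $N(\hat\theta,\hat I^{-1})$ tends to zero in probability.

Part (a) gives local asymptotic mixed normality along convergent subsequences, and efficiency of the MLE in the sense of Jeganathan (1982).

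Random normalization is needed in this generality. For example, let $p=1$ and $\beta_0=0$. Let the covariate vanish outside one cell, where it takes the values $\pm1$ equally often on a growing number of replicates. If $\eta$ is that cell's predictor, then $J_{11}=E[b''(\eta)\mid y]=b''(\eta)+o_P(1)$, which remains random.

**Theorem 3 (more factors).** Let $K\ge3$ and assume (A1)–(A3). The conclusions of Theorem 2 hold under either of the following conditions:

1. the number of observations per level is uniformly bounded;
2. for some $\epsilon>0$, all leverages in the mixed-model equations are at most $q^{-\epsilon}$, meaning that
$$(x_e^\top a-z_e^\top\xi)^2\le q^{-\epsilon}\big(|Xa-Z\xi|^2+|\xi|^2\big)\quad\text{for all }e,a,\xi.$$

There are designs with $K=3$ satisfying (A1)–(A3) for which the expansion in Theorem 2(a) fails.

These results concern the exact likelihood, the logistic link and random intercepts. We do not treat zero variances or compute the limit of $J$ for particular designs.

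### Method

Section 3 strengthens the subset argument with the Prékopa–Leindler inequality, so that the subset need not consist of independent blocks. Sections 4 and 5 express the third derivative of $\ell$ through a Poisson equation and bound it by a maximum principle on the design graph. Section 6 couples data sets generated at nearby parameters so that their scores nearly agree. This coupling replaces the central limit theorem.

## 2. Preliminaries

Fix a compact box $\Theta^+\subset\mathbb R^p\times(0,\infty)^K$ containing $\Theta$ in its interior. All estimates are uniform over $\Theta^+$. Constants $c,C>0$ depend on the design only through the constants in (A1) and (A3). The Euclidean norm is $|\cdot|$, and $P,E$ without a subscript refer to $\theta_0$ unless stated otherwise. For a level $i$ and a vector indexed by factors, such as $v$, we write $v_i$ for the entry of the factor containing $i$.

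For a direction $h=(a,s)\in\mathbb R^p\times\mathbb R^K$, put $w=(I+ZZ^\top)^{-1}Xa$ and $\gamma=Z^\top w$. Then
$$Xa=w+Z\gamma,\qquad \|h\|^2=|w|^2+|\gamma|^2+\sum_i s_i^2,\qquad \|Xa\|_\infty+\|s\|_\infty\le C\lambda^{-1/2}\|h\|.\tag{1}$$
We represent the responses as $y_e=1\{y_e^*>0\}$, where the $y_e^*-\eta_e$ are independent standard logistic variables, independent of $u$.

**Lemma 1.** (a) Suppose $|s_k|\le v_k/2$ for all $k$. The likelihood ratio of $\theta+h$ to $\theta$ based on $y^*$ has second moment at most $e^{C\|h\|^2}$ under $\theta$. The same holds for $y$, and for any other parameter-free randomized function of $y^*$.

(b) If $\|h\|\le1$, then $E_\theta|\partial_h^j\ell(\theta)|^n\le C_n$ for $j=1,2,3$ and every $n$.

*Proof.* Under $\theta+th$, use $u+t\gamma$ as the latent vector. Its coordinates are $N(t\gamma_i,v_i+ts_i)$, and the remaining part of the predictor is $X\beta+tw$.

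For (a), the likelihood ratio of this latent vector together with $y^*$ has second moment
$$\prod_e\frac{1+2\cosh w_e}{3}\ \prod_i\frac{v_i\,e^{\gamma_i^2/(v_i-s_i)}}{(v_i^2-s_i^2)^{1/2}}\le e^{C\|h\|^2}.$$
Now apply the conditional Jensen inequality.

For (b), let $L(t)$ be the joint log density of the latent vector and $y$. At $t=0$,
$$L'=\sum_ew_e(y_e-\mu(\eta_e))+\sum_i\Big(\frac{\gamma_iu_i}{v_i}+\frac{s_i(u_i^2-v_i)}{2v_i^2}\Big),$$
$$|L''|+|L'''|\le C|w|^2+C\sum_i(\gamma_i^2+s_i^2)(1+u_i^2).$$
By (1), these variables have bounded moments of every order. Finally, $\partial_h^j\ell$ is a fixed polynomial in conditional expectations, given $y$, of monomials in $L',L'',L'''$. ∎

In particular, parameters at bounded $\|\cdot\|$-distance give mutually contiguous laws.

## 3. Global separation and the proof of Theorem 1

Write $\theta_0=(\beta^0,v^0)$, and let $\theta^1=(\beta^1,v^1)=\theta_0+(a,s)\in\Theta^+$. Bars denote midpoints.

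The Prékopa–Leindler inequality (see Brascamp and Lieb 1976) states that, for nonnegative lower semicontinuous $f,g$,
$$\Big(\int f\int g\Big)^{1/2}\le\int\sup_\omega\{f(u+\omega)g(u-\omega)\}^{1/2}\,du.\tag{2}$$
We use it with two scalar identities. Let $\phi_v$ be the $N(0,v)$ density and let $\mathrm{Ber}(y\mid\eta)=e^{y\eta-b(\eta)}$. Then
$$\sqrt{\phi_{v^0}(u+\omega)\phi_{v^1}(u-\omega)}=\frac{\bar v^{1/2}}{(v^0v^1)^{1/4}}\,\phi_{\bar v}(u)\exp\Big\{-\frac{\bar v}{2v^0v^1}\Big(\omega+\frac{su}{2\bar v}\Big)^2\Big\},\tag{3}$$
$$\sqrt{\mathrm{Ber}(y\mid\eta-r)\,\mathrm{Ber}(y\mid\eta+r)}=\mathrm{Ber}(y\mid\eta)\{1+2b''(\eta)(\cosh r-1)\}^{-1/2}.\tag{4}$$
The prefactor in (3) is at most $e^{Cs^2}$. Put $\sigma_k=|\log(v_k^1/v_k^0)|$, which is comparable to $|s_k|$.

### 3.1 A single pair of observations

Fix a factor $k$ and two possibly empty sets $\mathcal K_1,\mathcal K_2$ of other factors. For $\zeta\in\mathbb R^2$, let $\Pi(\cdot\mid v,\zeta)$ be the law of two responses with predictors $\zeta_j+g_0+g_j$, $j=1,2$. Here $g_0,g_1,g_2$ are independent centred normal variables with $\operatorname{Var}g_0=v_k$ and $\operatorname{Var}g_j=\sum_{k'\in\mathcal K_j}v_{k'}$.

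Assume that $\sigma:=\sigma_k>0$ and that $\sigma_{k'}\le\sigma$ for $k'\in\mathcal K_1\cup\mathcal K_2$. Define
$$f_y(r)=\tfrac12\log\Pi(y\mid v^0,\zeta-r)+\tfrac12\log\Pi(y\mid v^1,\zeta+r)-\log\Pi(y\mid\bar v,\zeta).$$
Let $\bar E$ denote expectation over $y\sim\Pi(\cdot\mid\bar v,\zeta)$.

**Lemma 2.** (a) For all $y,\zeta,r$, we have $f_y(r)\le C_0\sigma^2$.

(b) For every $R$ there are $c_R,\tau_R>0$ and $M_R<\infty$ with the following property. For every $\zeta$, the square $\{r:\|\zeta-r\|_\infty\le R\}$ can be cut by at most $M_R$ lines into cells $Q$ satisfying
$$\Big(\bar E\exp\{\nu\sup_Qf_y\}\Big)^{1/\nu}\le e^{-c_R\sigma^2}\qquad\text{for }1\le\nu\le\max(1,\tau_R/\sigma^2).$$

*Proof.* Part (a) follows from (2)–(4), applied to the at most $2K-1$ effects that make up $g_0,g_1,g_2$. In (b), constants may depend on $R$.

*Identifiability with free offsets.* We first show that on the square
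$$\bar E e^{f_y(r)}\le1-c\sigma^2.\tag{5}$$
Let $\Psi(v,\pi)$ be the probability of $(1,1)$ when the offsets are adjusted to give marginal success probabilities $\pi\in(0,1)^2$. This is a smooth function. Write $\Psi_{k'}=\partial\Psi/\partial\log v_{k'}$.

Put $\mu_j(x)=E\mu(x+g_j)$, so that $\Psi=E[\mu_1(\zeta_1+g_0)\mu_2(\zeta_2+g_0)]$. Increasing $\operatorname{Var}g_1$ at fixed margins changes the first factor at rate $\mu_1'\cdot(\mu_1''/(2\mu_1')+\dot\zeta_1)$. This rate has mean zero. Since $\mu_1'$ is log-concave, it changes sign from positive to negative as $g_0$ increases. Its integral against the increasing second factor is therefore nonpositive. The same holds for $g_2$, so $\Psi_{k'}\le0$ for $k'\ne k$.

Next, scale both $G_j=g_0+g_j$ by a common factor, again at fixed margins. Then $\mu(\zeta_1+G_1)$ changes at rate $\mu'\cdot(G_1+\dot\zeta_1)$. This has mean zero and changes sign from negative to positive, while $E[\mu(\zeta_2+G_2)\mid G_1]$ is strictly increasing. The same holds with the indices exchanged. Hence $\sum_{k'}\Psi_{k'}>0$, where the sum includes $k$.

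Join $v^0$ and $v^1$ by a segment in logarithmic coordinates, oriented so that $v_k$ increases. The derivative of $\Psi$ along it is at least $\sigma\sum_{k'}\Psi_{k'}$. Therefore
$$|\Psi(v^1,\pi)-\Psi(v^0,\pi)|\ge c\sigma$$
uniformly for $\pi$ in compact sets.

Let $\Delta$ be the total variation distance between $\Pi(\cdot\mid v^0,\zeta-r)$ and $\Pi(\cdot\mid v^1,\zeta+r)$. The margins of the first law lie in a compact subset of $(0,1)^2$, and those of the second differ from them by at most $\Delta$. If $\Delta$ is below a small constant, smoothness of $\Psi$ gives $c\sigma\le C\Delta$. Otherwise the same bound holds because $\sigma$ is bounded. The left side of (5) is the Hellinger affinity of these laws, which is at most $1-\Delta^2/2$. This proves (5).

*The partition.* Every derivative of $\mathrm{Ber}(y\mid\cdot)$ is bounded by a constant times $\mathrm{Ber}(y\mid\cdot)$. By the heat equation, $v$-derivatives of $\Pi$ are combinations of $\zeta$-derivatives. Thus each derivative of $\log\Pi$ of positive order is bounded uniformly in $\zeta$.

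The Brascamp–Lieb inequality says that $\operatorname{Var}G\le E[\nabla G^\top(\nabla^2U)^{-1}\nabla G]$ under a density $e^{-U}$ with $\nabla^2U\succ0$. Applied to the conditional law of the effects, it gives
$$-\nabla_\zeta^2\log\Pi\succeq E[(W^{-1}+V)^{-1}\mid y]\succ0 .$$
Here $W=\operatorname{diag}(b''(\eta_1),b''(\eta_2))$ and $V=\operatorname{Cov}(G_1,G_2)$. So $\log\Pi$ is concave in the offsets, and uniformly so within distance one of $\zeta-r$. Taylor expansion in $v$ about $\bar v$ now gives, on the square,
$$f_y(r)\le C\sigma^2+C\sigma(|r|\wedge1)-c(|r|\wedge1)^2 .$$
We also have $|f_y(0)|\le C\sigma^2$ and $|\nabla f_y(r)|\le C(\sigma+|r|)$ everywhere.

Choose $T$ large and then $\sigma_*\le1/T$ small. Suppose $\sigma\le\sigma_*$. Where $\|r\|_\infty\ge T\sigma$, we have $f_y\le-\sigma^2$ for all $y$. Cut the region $\|r\|_\infty\le T\sigma$ by a grid whose mesh is a small fixed multiple of $\sigma$. By (5) and Jensen's inequality, each resulting cell has $\bar E\sup_Qf_y\le-c\sigma^2$ and $|\sup_Qf_y|\le C\sigma^2$. Hoeffding's lemma gives
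$$\nu^{-1}\log\bar E e^{\nu\sup_Qf_y}\le-c\sigma^2+C\nu\sigma^4\le-c\sigma^2/2\qquad(\nu\le\sigma_*^2/\sigma^2).$$

If $\sigma>\sigma_*$, use a sufficiently fine grid of fixed mesh. Since $f_y$ is uniformly Lipschitz, (5) gives the claim for $\nu=1$. Take $\tau_R=\sigma_*^2$. ∎

### 3.2 The full data

**Proposition 3.** For every $\delta>0$ there is an event $\mathcal G$ with $P(\mathcal G)\ge1-\delta$ such that, for all $\theta^1\in\Theta^+$ and all $j$,
$$\rho:=E\Big[1_{\mathcal G}\big(P_{\theta^1}(y)/P_{\theta_0}(y)\big)^{1/2}\Big]\le C_{j,\delta}(1+\|\theta^1-\theta_0\|)^{-j}.$$

*Proof.* Put $A^2=|w|^2+|\gamma|^2$ and $\Sigma^2=\sum_is_i^2$, so that $\|\theta^1-\theta_0\|^2=A^2+\Sigma^2$. We prove
$$\rho\le C_je^{C\Sigma^2}(1+A)^{-j}\qquad\text{and}\qquad\rho\le e^{-c_\delta\Sigma^2},\tag{6}$$
with $C$ independent of $j$. A weighted geometric mean of these bounds gives the proposition. For both we start from
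$$\rho\le\sum_y\{P(y,\mathcal G)P_{\theta^1}(y)\}^{1/2}\le1.\tag{7}$$

*Step 1: the first bound.* We may assume $A\ge1$. Drop $\mathcal G$ and apply (2)–(4) to all the random effects. Put
$$r=Xa/2-Z\omega,\qquad \omega_i^\circ=\omega_i+\frac{s_iu_i}{2\bar v_i},\qquad W=\operatorname{diag}b''(X\bar\beta+Zu).$$
We have $1+2W_e(\cosh r_e-1)\ge\cosh(\sqrt{2W_e}\,r_e)$, and $\prod_e\cosh t_e\ge\cosh|t|$ for any vector $t$. Summing over $y$ gives
$$\rho\le Ce^{C\Sigma^2}E_{\bar\theta}\sup_\omega\exp\{-c|W^{1/2}r|-c|\omega^\circ|^2\}.$$
By (1),
$$A^2/2=w^\top r+\gamma^\top\omega^\circ-\sum_i\frac{\gamma_is_iu_i}{2\bar v_i}.$$
The last sum is centred normal with variance at most $CA^2$, and each $W_e^{-1}$ has bounded moments of every order. Hence, outside an event of probability $C_jA^{-j}$, that sum is at most $A^2/4$ in absolute value and $\sum_ew_e^2/W_e\le A^3$. Cauchy–Schwarz then gives $|W^{1/2}r|+|\omega^\circ|\ge A^{1/2}/4$ for every $\omega$. This proves the first bound in (6).

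*Step 2: selecting pairs.* Let $\epsilon>0$, to be fixed in Step 3. For each $k$, choose a pair of observations as in (A3) for each of $n_0\ge c_0m_k$ levels. We claim that there are a subfamily of $n_k\ge c_\epsilon m_k$ pairs, and a set of at most $\epsilon n_k$ levels called *hubs*, such that each non-hub level occurs in at most one pair of the subfamily.

Each pair contains $j_0=2K-2$ levels of other factors. Let the degree of such a level be the number of pairs containing it, and put $B=j_0^2(j_0+1)/\epsilon$. For some $t\in\{0,\dots,j_0\}$, at least $n_0/(j_0+1)$ pairs contain no level with degree in $(B^t,B^{t+1}]$. Take as hubs the levels of degree greater than $B^{t+1}$. There are at most $j_0n_0/B^{t+1}$ of them. Greedy selection gives at least $n_0/(j_0(j_0+1)B^t)$ pairs with disjoint sets of non-hub levels. This proves the claim.

Let $\mathcal G$ be the event that, for each $k$, the sum of $u_i^2$ over all selected pairs and all levels in each pair is less than $R'n_k$. By Markov's inequality, $P(\mathcal G)\ge1-\delta$ for some $R'$ that depends on $\delta$ but not on $\epsilon$.

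Now fix $\theta^1$ with $s\ne0$. Order the factors so that $\sigma_1\ge\dots\ge\sigma_K$, and choose $k$ to maximize $L^{-k}m_k\sigma_k^2$, where $L=K/(\epsilon c_\epsilon)\ge1$. For $k'<k$ we then have $m_{k'}\sigma_{k'}^2\le m_k\sigma_k^2/L$, and so $m_{k'}\le m_k/L$.

Use the pairs selected for $k$, and add all levels of the factors $k'<k$ to their hubs. With $n=n_k$ and $\sigma=\sigma_k$, the resulting hub set $\mathcal H$ satisfies
$$|\mathcal H|\le2\epsilon n,\qquad\sum_{i\in\mathcal H}\sigma_i^2\le2\epsilon n\sigma^2,\qquad n\sigma^2\ge c'_\epsilon\Sigma^2.\tag{8}$$
Given the hub effects, the pairs are independent, and each satisfies the assumptions of Lemma 2.

*Step 3: the second bound.* For pair $\alpha$, let $\zeta_\alpha^0\in\mathbb R^2$ be the part of its predictors coming from $\beta^0$ and the hubs. On $\mathcal G$ we have $\sum_\alpha|\zeta_\alpha^0|^2<Rn$, with $R$ independent of $\epsilon$.

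In the sum in (7), replace $\mathcal G$ by this larger event and discard all observations outside the selected pairs. Neither operation decreases the sum, the second by Cauchy–Schwarz. Apply (2) and (3) to the hub effects alone. This gives
$$\rho\le e^{C\epsilon n\sigma^2}E_{\bar\theta}\sup_\omega\exp\sum_\alpha f_{\alpha,y_\alpha}(r_\alpha).\tag{9}$$
Here $\zeta_\alpha$ is the part of the predictors coming from $\bar\beta$ and the hubs, and $r_e=x_e^\top a/2-\sum_{i\in\mathcal H}z_{ei}\omega_i$. The supremum is over $\omega\in\mathbb R^{\mathcal H}$ with $\sum_\alpha|\zeta_\alpha-r_\alpha|^2<Rn$.

Condition on the hub effects. Put $R_1=\sqrt{2R}$ and $c_1=c_{R_1}$, and choose $R_2\ge R_1$ with $C_0R/R_2^2\le c_1/4$. For each pair, superimpose the partitions of Lemma 2(b) for $R_1$ and $R_2$, including the sides of both squares. This uses at most $M$ lines. Put $\tau=\tau_{R_1}\wedge\tau_{R_2}$ and $\nu=\max(1,\tau/\sigma^2)$. The constants $c_1,M,\tau$ do not depend on $\epsilon$.

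Each admissible $\omega$ determines a list of cells $(Q_\alpha)$. At least $n/2$ of these cells lie in the $R_1$-square, and at most $Rn/R_2^2$ lie outside the $R_2$-square. By independence and Lemma 2,
$$\Big\|\exp\sum_\alpha\sup_{Q_\alpha}f_{\alpha,y_\alpha}\Big\|_{L^\nu}\le e^{-c_1n\sigma^2/4}.$$
The list is determined by membership of $\omega$ in $Mn$ half-spaces of $\mathbb R^{\mathcal H}$. The number of possible lists is therefore at most
$$\sum_{j\le2\epsilon n}\binom{Mn}{j}\le\Big(\frac{eM}{2\epsilon}\Big)^{2\epsilon n}\le e^{c_1\tau n/8}$$
when $\epsilon$ is small.

The expected maximum of $m$ nonnegative variables is at most $m^{1/\nu}$ times their largest $L^\nu$ norm. Since $1/\nu\le\sigma^2/\tau$, the expectation in (9) is at most $e^{-c_1n\sigma^2/8}$. Take $\epsilon$ small enough that also $C\epsilon\le c_1/16$. Then (8) gives the second bound in (6). ∎

The next step follows the method of Ibragimov and Has'minskii (1981).

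**Corollary 4.** For every $\delta>0$ there is $R$ such that, for large $N$, with probability at least $1-2\delta$,
$$\sup_{|t|\ge R,\ \theta_t\in\Theta}e^{\Lambda(t)}\le\delta\qquad\text{and}\qquad\int_{|t|\ge R,\ \theta_t\in\Theta}e^{\Lambda(t)}\,dt\le\delta.$$

*Proof.* Cover the region by unit lattice cubes $Q$. For large $N$, they correspond to subsets of $\Theta^+$. Put $G=1+|\nabla\Lambda|^{d+1}$. Sobolev's inequality, applied to $e^{\Lambda/(2d+2)}$, gives $\sup_Qe^{\Lambda/2}\le C\int_Qe^{\Lambda/2}G$.

By Hölder's inequality, Proposition 3 and Lemma 1(b),
$$E[1_{\mathcal G}e^{\Lambda(t)/2}G(t)]\le\big(E1_{\mathcal G}e^{\Lambda(t)/2}\big)^{1/2}\big(E_{\theta_t}G(t)^4\big)^{1/4}\le C_\delta(1+|t|)^{-d-1}.$$
Thus $E[1_{\mathcal G}\sum_Q\sup_Qe^{\Lambda/2}]\le C_\delta/R$. Both quantities in the statement are at most the square of this sum. Apply Markov's inequality. ∎

*Proof of Theorem 1.* Since $\Lambda\ge0$ at a maximizer, Corollary 4 gives the upper bound. For the lower bound, take $h=\Gamma^{-1}l/(l^\top\Gamma^{-1}l)^{1/2}$. Then $\|h\|=1$, so the laws at $\theta_0$ and $\theta_0+h$ are contiguous, while $l^\top h=(l^\top\Gamma^{-1}l)^{1/2}$. ∎

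## 4. The third derivative of the log-likelihood

Fix $y$, $\theta$ and $h=(a,s)$ with $\|h\|\le1$. Let $e^{-U(t,u)}$ be the joint density of $(u,y)$ at $\theta+th$. In Sections 4–6, $\nabla$ acts on $u$, and derivatives of $U$ are evaluated at $t=0$. Write $\langle\cdot\rangle=E_\theta[\,\cdot\mid y]$, and put
$$W=\operatorname{diag}(b''(\eta_e)),\qquad D=\operatorname{diag}(1/v_i),\qquad B=\operatorname{diag}(-s_i/v_i^2),\qquad F=\partial_tU.$$
Then
$$H:=\nabla^2U=Z^\top WZ+D\succeq cI,\qquad\nabla F=Z^\top WXa+Bu.$$

Let $\mathcal L=-\Delta+\nabla U\cdot\nabla$, and solve the Poisson equation
$$\mathcal L\varphi=\bar F:=F-\langle F\rangle .$$
This device for covariances goes back to Helffer and Sjöstrand (1994). See also Ball, Barthe and Naor (2003) for second derivatives of marginals.

Explicitly, $\varphi(u)=\int_0^\infty E\bar F(u_t)\,dt$, where $u_t$ is the Langevin diffusion with generator $-\mathcal L$ started at $u$. For a fixed design, $U$ is uniformly convex and its $u$-derivatives of order at least two are bounded. So all derivatives of $u_t$ in its starting point decay exponentially. Consequently $\varphi$ is smooth with derivatives of polynomial growth, which justifies the integrations by parts below.

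Define
$$\xi=\nabla\varphi,\qquad M=\nabla^2\varphi,\qquad r=Xa-Z\xi,\qquad\mathcal E=r^\top Wr+|\xi|^2.$$
Differentiating the Poisson equation once and twice gives
$$\mathcal L\xi+H\xi=\nabla F,\tag{10}$$
$$\mathcal LM+HM+MH=\nabla^2F-\nabla^3U[\xi]=Z^\top\operatorname{diag}(b'''(\eta_e)r_e)Z+B.\tag{11}$$
Integration by parts gives
$$\langle G\bar F\rangle=\langle\nabla G\cdot\xi\rangle,\qquad\langle\psi(G)\cdot\mathcal LG\rangle=\sum_i\langle\partial_i\psi(G)\cdot\partial_iG\rangle\ge0.\tag{12}$$
In the second formula, $G$ may be vector- or matrix-valued, and $\psi$ is a locally Lipschitz gradient of a convex function of polynomial growth.

**Lemma 5.** We have $\langle\mathcal E\rangle\le C\langle1+|Bu|^2\rangle$, $\ E_\theta\mathcal E\le C$, and $E_\theta\sum_eW_er_e^4\le C$. With $|M|=(M^2)^{1/2}$ and $j\in\{2,3\}$,
$$\langle\operatorname{tr}H|M|^j\rangle\le C\Big\langle\sum_eW_e|r_e|^j\Big\rangle+C\sum_i|s_i|^j.\tag{13}$$

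*Proof.* Put $\xi^0=\xi-\gamma$, so that $Z\xi^0=w-r$. By (10), pointwise,
$$\xi^0\cdot\mathcal L\xi^0=(w-r)^\top Wr+\xi^0\cdot(Bu-D\xi)\le C(1+|Bu|^2)-c\,\mathcal E.\tag{14}$$
All moments of $|Bu|$ are bounded. Averaging (14) and using (12) proves the first two claims.

Multiply (14) by $|\xi^0|^2$ and average again. Since $|\xi^0|^2\le2+2\mathcal E$, Young's inequality gives $E_\theta|\xi^0|^2\mathcal E\le C$. The fourth-moment bound follows because $\|r\|_\infty\le1+\sqrt K|\xi^0|$.

For (13), pair (11) with $M|M|^{j-2}$, the gradient of the convex function $\operatorname{tr}|M|^j/j$. Since $|b'''|\le b''$,
$$2\langle\operatorname{tr}H|M|^j\rangle\le\Big\langle\sum_eW_e|r_e|\,z_e^\top|M|^{j-1}z_e+\sum_i\frac{|s_i|}{v_i^2}(|M|^{j-1})_{ii}\Big\rangle.$$
For $x\ge0$ we have $x|M|^{j-1}\preceq x^jI+|M|^j$. Use this with $x=|r_e|$ and with $x=|s_i|/v_i$. The terms containing $|M|^j$ add up to $\operatorname{tr}H|M|^j$, which is absorbed on the left. ∎

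Define
$$\kappa_N=\sup_{\theta\in\Theta^+,\ \|h\|\le1}E_\theta\sum_eW_e|r_e|^3 .$$
This plays the role of a Lyapunov ratio for the residual weights $r_e$.

**Proposition 6.** For $\|h\|\le1$, $\ E_\theta|\partial_h^3\ell(\theta)|\le C(\kappa_N+\lambda^{-1/2})$.

*Proof.* Differentiating the likelihood integral gives
$$\partial_h^3\ell=-\langle U_{ttt}\rangle+3\langle U_{tt}\bar F\rangle-\langle\bar F^3\rangle.$$
By (12), $\langle U_{tt}\bar F\rangle=\langle\nabla U_{tt}\cdot\xi\rangle$. Two applications of (12) give
$$\langle\bar F^3\rangle=2\langle\xi^\top\nabla^2F\,\xi+\nabla F^\top M\xi\rangle.$$
Now pair (11) with $\xi\xi^\top$. Use the symmetry of $\mathcal L$, the identity $\mathcal L(\xi\xi^\top)=(\mathcal L\xi)\xi^\top+\xi(\mathcal L\xi)^\top-2M^2$, and (10). The result is
$$2\langle\nabla F^\top M\xi\rangle=\langle\xi^\top\nabla^2F\,\xi-\nabla^3U[\xi,\xi,\xi]+2\operatorname{tr}M^3\rangle.$$
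Combining these formulas,
$$\begin{aligned}-\partial_h^3\ell&=\Big\langle\frac{d^3}{dt^3}\Big|_{t=0}U(t,u-t\xi(u))+2\operatorname{tr}M^3\Big\rangle\\&=\Big\langle\sum_eb'''(\eta_e)r_e^3+\sum_i\Big(\frac{s_i^3}{v_i^3}-\frac{3s_i(s_iu_i+v_i\xi_i)^2}{v_i^4}\Big)+2\operatorname{tr}M^3\Big\rangle.\end{aligned}$$
Apply Lemma 5, the bound $H\succeq cI$, and $\|s\|_\infty\le\lambda^{-1/2}$. ∎

## 5. A maximum principle for two factors

**Proposition 7.** If $K=2$, then $\kappa_N\le C\lambda^{-1/6}$.

*Proof.* Replace the effects of the second factor by their negatives. This changes neither the model nor $\Gamma$, $W$ or $r$. Each observation is now an edge of a multigraph, with $z_e^\top\xi=\xi_i-\xi_{i'}$. Since $r$ is linear in $h$, we may treat the cases $a=0$ and $s=0$ separately.

*Variance directions ($a=0$).* Pair (10) with $(\xi_i|\xi_i|)_i$. Using (12) and the inequality $(x-x')(x|x|-x'|x'|)\ge|x-x'|^3/2$, we get
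$$\Big\langle\tfrac12\sum_eW_e|r_e|^3+c\sum_i|\xi_i|^3\Big\rangle\le C\Big\langle\sum_i|s_iu_i|\,\xi_i^2\Big\rangle.$$
Young's inequality gives $E_\theta\sum_eW_e|r_e|^3\le C\sum_i|s_i|^3\le C\lambda^{-1/2}$.

*Regression directions ($s=0$).* Let $\alpha=C\lambda^{-1/2}$ be the bound on $\|Xa\|_\infty$ from (1). We show that $\|\xi\|_\infty\le C\alpha^{1/3}$ at every $(u,y)$. Then $\|r\|_\infty\le C\lambda^{-1/6}$, and $E_\theta\mathcal E\le C$ finishes the proof.

Let $\Phi_t=\partial u_t/\partial u$, so that $\dot\Phi_t=-H(u_t)\Phi_t$. Then
$$\xi(u)=\lim_{T\to\infty}E\int_0^T\Phi_t^\top\nabla F(u_t)\,dt.$$
On each diffusion path, the integral equals $\zeta(T)$, where
$$\zeta(t)=(\Phi_{T-t}^\top)^{-1}\int_{T-t}^T\Phi_{t'}^\top\nabla F(u_{t'})\,dt'.$$
This function solves
$$\dot\zeta=Z^\top W(t)(Xa-Z\zeta)-D\zeta,\qquad\zeta(0)=0,\tag{15}$$
with continuous weights $0\le W_e(t)\le1/4$. It therefore suffices to bound every solution of an equation of the form (15).

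The calculation in (14) gives $\frac d{dt}|\zeta-\gamma|^2\le C-c|\zeta-\gamma|^2$. Hence $|\zeta(t)|\le R$ for all $t$, with $R$ a constant. For an integer $L\ge1$, define the barrier
$$T_j=2Rj/\sqrt L+\alpha j(2L-j),\qquad0\le j\le L.$$
Its increments are positive and decrease by $2\alpha$ at each step. We claim that
$$\sum_{i\in A}\zeta_i(t)<T_{|A|}\qquad\text{for all $t$ and all sets of levels with }1\le|A|\le L.$$

The claim holds at time zero. Suppose equality first occurs at some positive time, for a set $A$ of size $j$. Cauchy–Schwarz excludes $j=L$. At that time, comparison with the sets obtained from $A$ by removing or adding one level gives
$$\zeta_i\ge T_j-T_{j-1}>0\quad(i\in A),\qquad\zeta_{i'}\le T_{j+1}-T_j\quad(i'\notin A).$$
Thus $\zeta_i-\zeta_{i'}\ge2\alpha$ across every edge leaving $A$.

Sum (15) over $A$. The edges inside $A$ cancel. Each edge leaving $A$ contributes at most $W_e(\alpha-2\alpha)\le0$. The term $-D\zeta$ contributes a strictly negative amount. So $\sum_{i\in A}\zeta_i$ has strictly negative derivative at a time when it first reaches the barrier from below. This contradiction proves the claim.

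Apply the claim to singletons, for both $\zeta$ and $-\zeta$. This gives $\|\zeta\|_\infty\le2R/\sqrt L+2\alpha L$. Take $L=\lceil\alpha^{-2/3}\rceil$. ∎

## 6. Approximate translation invariance

This section holds for every $K$. Fix $\tau\in\mathbb R^p\times(0,\infty)^K$, and write $h^*=\Gamma^{-1/2}\tau=(a^*,s^*)$. Draw independent $g_i\sim N(0,s_i^*)$, independently of everything else, and set
$$\Delta=Xa^*+Zg,\qquad\tilde u=u+g,\qquad\tilde y_e=1\{y_e^*+\Delta_e>0\}.$$
If $(u,y)$ follows the model at $\theta$, then $(\tilde u,\tilde y)$ follows it at $\theta+h^*$. The triple $(y,\tilde y,g)$ is a parameter-free randomized function of $y^*$.

**Proposition 8.** Uniformly over $\theta\in\Theta$ and $\|h\|\le1$,
$$E_\theta\big|\partial_h\ell(\theta;y)-\partial_h\ell(\theta+h^*;\tilde y)\big|\to0.$$

*Proof.* We show that both scores are close to the score $S^+$ of the triple in direction $h$.

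Suppose extra data $y^+$ are drawn from a conditional density $k_\theta(y^+\mid u,y)$. The joint likelihood is $\int ke^{-U}du$. Differentiate it, and use $\langle k\bar F\rangle=\langle\xi\cdot\nabla k\rangle$ from (12). This gives
$$S^+-\partial_h\ell(\theta;y)=E_\theta\big[(\partial_h-\xi\cdot\nabla)\log k\ \big|\ y,y^+\big].\tag{16}$$
Note that $(\partial_h-\xi\cdot\nabla)\eta_e=r_e$.

Put $\Omega=\max_e(e^{|\Delta_e|}-1)$. On factor $k$, the $m_k$ variables $g_i$ have standard deviation $O(m_k^{-1/4})$, and $m_k\to\infty$. Also $\|Xa^*\|_\infty\to0$. The usual exponential bound for Gaussian maxima therefore gives $E\Omega\to0$.

*From $y$ to the triple.* Take $y^+=(g,\tilde y)$. The density of $g$ depends on neither $u$ nor $\theta$. Given $(u,y,g)$, the $\tilde y_e$ are independent.

If $\Delta_e>0$, a response $1$ is unchanged, and a response $0$ becomes $1$ with probability $(1-e^{-\Delta_e})\mu(\eta_e+\Delta_e)$. The Fisher information about $\eta_e$ in this transition is at most
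$$(1-e^{-\Delta_e})\,b''(\eta_e+\Delta_e)\le\Omega W_e.$$
The case $\Delta_e<0$ is symmetric. Thus $(\partial_h-\xi\cdot\nabla)\log k$ is conditionally centred, with conditional variance at most $\Omega\,\mathcal E$. By (16) and Lemma 5,
$$E_\theta|S^+-\partial_h\ell(\theta;y)|\le E_\theta(\Omega\,\mathcal E)^{1/2}\le C(E\Omega)^{1/2}\to0.$$

*From $\tilde y$ to the triple.* Apply (16) to $(\tilde u,\tilde y)$ at $\theta+h^*$, with its own field $\tilde\xi$ and with extra data $(g,y)$. Put $\tilde v=v+s^*$. Given $(\tilde u,\tilde y)$, the $g_i$ are independent with laws
$$N\big(s_i^*\tilde u_i/\tilde v_i,\ s_i^*(1-s_i^*/\tilde v_i)\big).$$
Their contribution to $(\partial_h-\tilde\xi\cdot\nabla)\log k$ is conditionally centred, with conditional variance at most
$$C\sum_is_i^*\{\tilde\xi_i^2+s_i^2(1+\tilde u_i^2)\}.$$
The expectation of this quantity is $O(\|s^*\|_\infty)$, which tends to zero.

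Given also $g$, the vector $y$ is obtained from $\tilde y$ by the previous transition with $-\Delta$ in place of $\Delta$. Its contribution is bounded exactly as before. Hence $E_\theta|S^+-\partial_h\ell(\theta+h^*;\tilde y)|\to0$. ∎

## 7. Proof of Theorem 2

We use only (A1)–(A3) and $\kappa_N\to0$, so the proof applies to any $K$ for which the latter holds. Gradients now refer to $t$.

*Quadratic expansion.* By Proposition 6 and polarization, $E_{\theta_t}|\nabla^3\Lambda(t)|\to0$ uniformly for $|t|\le R$. By Lemma 1(b) and interpolation, the same holds for every moment. Lemma 1(a) and Cauchy–Schwarz transfer this to $P_{\theta_0}$. Morrey's inequality then gives
$$\sup_{|t|\le R}|\nabla^2\Lambda(t)+J|\le C_R\Big(\int_{|t|\le R}|\nabla^3\Lambda|^{d+1}\Big)^{1/(d+1)}\to_P0.\tag{17}$$
This proves the expansion in (a). Lemma 1(b) gives tightness of $(S,J)$.

*Nondegeneracy.* By Corollary 4, when $R$ is large, $\Lambda\le-1$ on the sphere $|t|=R$ with probability arbitrarily close to one. On that event, adding the expansions at $t$ and $-t$ gives $t^\top Jt\ge2-o_P(1)$ uniformly on the sphere. Thus every limit of $J$ is almost surely positive definite.

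*Mixed normality.* Use the coupling of Section 6. Apply Proposition 8 at $\theta_t$, and transfer the conclusion to $\theta_0$ by Lemma 1(a) for the triple. For every fixed $t$,
$$\nabla\Lambda(t;y)-\nabla\Lambda(t+\tau;\tilde y)\to_P0.$$
The law of $\tilde y$ is $P_{\theta_\tau}$, so (17) also holds for $\tilde y$ by contiguity. Therefore
$$S(y)-J(y)t-S(\tilde y)+J(\tilde y)(t+\tau)\to_P0.$$
Subtracting the case $t=0$ shows that $J(\tilde y)-J(y)\to_P0$.

That such invariance forces mixed normality is a classical idea (Sweeting 1980; Le Cam and Yang 2000), and the argument is short. Pass to a subsequence along which $(S,J)\Rightarrow(S_\infty,J_\infty)$. For bounded Lipschitz $f$,
$$E[f(J)e^{\Lambda(\tau)}]=Ef(J(\tilde y))=Ef(J)+o(1).$$
By Lemma 1(a), $e^{\Lambda(\tau)}$ is uniformly integrable. Passing to the limit gives
$$E[e^{\tau^\top S_\infty}\mid J_\infty]=e^{\tau^\top J_\infty\tau/2}\quad\text{almost surely}.$$
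This holds simultaneously for $\tau$ in a countable dense subset of $\mathbb R^p\times(0,\infty)^K$. By convexity and continuity it holds on that whole open set. A Laplace transform on an open set determines the law, so $S_\infty\mid J_\infty\sim N(0,J_\infty)$.

*The estimator.* By Theorem 1, $\hat t=\Gamma^{1/2}(\hat\theta-\theta_0)$ is tight. With probability tending to one it is therefore an interior critical point. By (17),
$$\hat t=J^{-1}S+o_P(1),\qquad\Gamma^{-1/2}\hat I\,\Gamma^{-1/2}=J+o_P(1).$$
In every limit, $J_\infty^{-1/2}S_\infty$ is standard normal and independent of $J_\infty$. This completes (a). It also gives (b), after passing to a further subsequence along which the direction of $\Gamma^{-1/2}l$ converges.

For (c), Corollary 4 also localizes the constrained maximizer. Up to $o_P(1)$, the statistic is the squared distance from $J^{-1/2}S$ to the subspace $J^{1/2}\Gamma^{1/2}(\mathcal A-\theta_0)$. Pass to a subsequence along which the subspaces $\Gamma^{1/2}(\mathcal A-\theta_0)$ converge. Given $J_\infty$, the limit is $\chi^2_j$.

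For (d), the posterior density of $t$ is proportional to $e^{\Lambda(t)}$ times a bounded prior ratio that tends to one uniformly on compact sets. By the expansion, nondegeneracy and Corollary 4, this unnormalized density is within $o_P(1)$ of $e^{t^\top S-t^\top Jt/2}$ in $L^1(dt)$. Normalize, and use the last display. ∎

## 8. Proof of Theorem 3

For the two positive statements it suffices to prove $\kappa_N\to0$.

*Bounded degree.* For $2<j<3$, let $\psi(x)=x|x|^{j-2}$. By homogeneity and compactness,
$$\Big(\sum_{k=1}^Kx_k\Big)\Big(\sum_{k=1}^K\psi(x_k)\Big)\ge-\epsilon_j\sum_{k=1}^K|x_k|^j,$$
where $\epsilon_j\to0$ as $j\downarrow2$. Since the degrees are bounded, some fixed $j>2$ satisfies $\psi(\xi)^\top H\xi\ge c\|\xi\|_j^j$.

Pairing (10) with $\psi(\xi)$ gives $E_\theta\|\xi\|_j^j\le CE_\theta\|\nabla F\|_j^j$. The matrices $Z$ and $Z^\top$ are bounded on $\ell^2$ and on $\ell^j$. By (1), $|Xa|\le C$, $\|Xa\|_\infty\to0$ and $\sum_i|s_i|^j\to0$. Hence $E_\theta\|r\|_j^j\to0$ uniformly. Interpolation with the fourth-moment bound of Lemma 5 gives $\kappa_N\to0$.

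*Small leverages.* Since $\max_i|u_i|=O_P(\sqrt{\log q})$, we have $\min_eW_e\ge q^{-\epsilon/2}$ with probability tending to one. On that event, $\|r\|_\infty^2\le q^{-\epsilon/2}\mathcal E$. Thus $\|r\|_\infty\to0$ in probability, uniformly in $\theta$ and $h$.

Put $G=1+\mathcal E$. Direct differentiation gives $|\nabla_u\sqrt G|^2\le C(\mathcal E+\operatorname{tr}HM^2)$. Because $H\succeq cI$, the inequality of Bakry and Émery (1985) gives
$$\langle G\log G\rangle\le\langle G\rangle\log\langle G\rangle+C\langle|\nabla_u\sqrt G|^2\rangle.$$
By Lemma 5, $E_\theta G\log G\le C$, so $\mathcal E$ is uniformly integrable. For every $T$,
$$E_\theta\sum_eW_e|r_e|^3\le E_\theta[\mathcal E\,(\|r\|_\infty\wedge T)]+T^{-1}E_\theta\sum_eW_er_e^4 .$$
Let $N\to\infty$ and then $T\to\infty$.

*The counterexample.* Take $p=1$ and $\beta_0=0$. The three factors have levels $A_1,\dots,A_n$; $B_0,\dots,B_{n-1}$; and $C_0,\dots,C_{n-1}$. Replicate each of the following cells $L$ times:
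$$(A_1,B_0,C_0);\qquad(A_j,B_j,C_0),\quad(A_j,B_0,C_j),\quad(A_{j+1},B_j,C_j)\qquad(1\le j<n).$$
The covariate is $1$ in the first cell and $0$ in the others. Add a single observation $y_\dagger$ in the cell $(A_n,B_0,C_0)$, with covariate $0$. Conditions (A1) and (A3) hold.

Put $V_j=u_{A_j}+u_{B_0}+u_{C_0}$. Then $V_1=\eta(A_1,B_0,C_0)-\beta$ and
$$V_{j+1}=2V_j+\eta(A_{j+1},B_j,C_j)-\eta(A_j,B_j,C_0)-\eta(A_j,B_0,C_j).$$
So the predictor of $y_\dagger$ is $T-2^{n-1}\beta$, where $T$ is a fixed linear combination of the replicated cells' predictors. Under $\theta_0$, $T\sim N(0,v_1+v_2+v_3)$.

As $L\to\infty$, the quantity $\Gamma_{11}=\min_\gamma(|X-Z\gamma|^2+|\gamma|^2)$ increases to the minimum $\Gamma_\infty$ over those $\gamma$ that fit the replicated cells exactly. The residual at $y_\dagger$ forces $\Gamma_\infty\ge4^{n-1}$. The choice $\gamma_{A_j}=2^{j-1}$, $\gamma_{B_j}=\gamma_{C_j}=-2^{j-1}$ for $j\ge1$, and $\gamma_{B_0}=\gamma_{C_0}=0$ gives $\Gamma_\infty\le3\cdot4^{n-1}$. Hence $c_n:=2^{n-1}\Gamma_\infty^{-1/2}$ lies in $[3^{-1/2},1]$.

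Each replicated cell, in the order listed, introduces a new level. Their predictors therefore have a nonsingular Gaussian law whose mean is linear in $\beta$. By martingale convergence, as $L\to\infty$ the likelihood ratio converges to the one based on these predictors and $y_\dagger$. Along the $\beta$-axis, $\Lambda(t)$ thus converges to a quadratic polynomial in $t$ minus $b(T-c_nt)$.

The third difference of this limit at $t=0,1,2,3$ is
$$b(T)-3b(T-c_n)+3b(T-2c_n)-b(T-3c_n),$$
which does not tend to zero in probability as $n\to\infty$. If $L=L_n$ grows fast enough, then (A2) holds and the quadratic expansion fails. ∎
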